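# The Scaling Limit of the Ground State of the Critical Random Transverse-Field Ising Spin Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, sample by sample, the large-scale form of the ground state of the critical random transverse-field Ising ring. The rescaled spin field converges, with all its correlation functions, to a sum of measures with independent signs, constructed from a single Brownian path. The proof is for the full Hamiltonian and any strength of disorder. As a consequence, the structure factor divided by its mean converges, with all its moments, to a universal random variable which is not constant. This proves the failure of self-averaging conjectured by Fisher and observed by Young and Rieger, and identifies the limiting distribution.

## I. INTRODUCTION

At a quantum critical point with quenched disorder, a single large sample need not resemble the average. The standard example is the ring

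$$
{\cal H}=-\sum_{i=1}^L J_i\sigma^z_i\sigma^z_{i+1}-\sum_{i=1}^L h_i\sigma^x_i . \tag{1}
$$

Young and Rieger [1] solved it numerically for $L\le128$. At criticality they found that the logarithm of the gap $\Delta E$ scales as $\sqrt L$, and that the correlations $C_{ij}=\langle\sigma_i^z\sigma_j^z\rangle$ are very broadly distributed. They also studied the structure factor

$$
S(q)=\frac1L\sum_{j,l}C_{jl}e^{iq(j-l)} ,
$$

and recorded Fisher's expectation that $S(0)/S_{\rm av}(0)$ has a broad distribution which becomes independent of $L$. Here we prove this by finding the scaling limit of the whole spin field.

We take the $J_i$ and $h_i$ positive and independent, with one distribution for the bonds and one for the fields. Writing $E$ for the disorder average, we assume that $|\ln J|$ and $|\ln h|$ have a finite exponential moment and that

$$
E\ln J=E\ln h,\qquad D={\rm var}\ln J+{\rm var}\ln h>0 .
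$$

The rectangular and bimodal distributions of Ref. [1] are both included.

Section II reviews earlier work and states the result. Section III bounds the magnetization in terms of a random walk, and Section IV treats the gap. Section V finds the magnetic moment of a large cluster. Section VI derives the limit of the correlation functions, Section VII applies it to the structure factor, and Section VIII concludes.

## II. ANALYTICAL RESULTS

### A. Earlier work

Building on McCoy and Wu and on Shankar and Murthy [2], Fisher [3] studied Eq. (1) by decimating the strongest couplings. He predicted that a cluster of length $l$ has a moment of order $l^{\phi/2}$, where $\phi=(1+\sqrt5)/2$. Fisher and Young [4] used the same method to obtain the distributions of the end-to-end correlation and of the gap, including the gap on a ring.

Decimation acts on the extrema of a random walk [5,6], and this picture has recently been applied to bulk zero modes [7]. Lack of self-averaging at other random critical points is discussed in Ref. [8].

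On the rigorous side, there are bounds on the gap of open chains [9] and determinant formulas for the magnetization of layered models [10]. The decimation picture has been justified for the classical random-field chain [11]. The representation of a critical spin field by signed cluster measures goes back to work on the pure planar Ising model [12].

The exponents below, and the decimation rule, are Fisher's. What is new is the limit law of the spin field and of $S(q)$, and the proof that the exact ground state obeys it. We know of no earlier determination of this law.

### B. The scaling limit

Define a walk by

$$
V_k-V_{k-1}=\ln J_{k-1}-\ln h_k,\qquad V_0=0 .
$$

By the theorems of Donsker and Skorokhod, all sizes $L$ can be put on one probability space so that $V_{\lfloor Lt\rfloor}/\sqrt{DL}$ converges uniformly to a standard Brownian motion $B(t)$. We use such a space, and set $B(t+1)=B(t)+B(1)$.

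An *ascent* is an interval on which the path is lowest at the left end and highest at the right end. A *descent* is the reverse. For small $\eta$, the $\eta$-extrema of $B$ [6] cut the ring into finitely many alternating ascents and descents. These *$\eta$-slopes* have height at least $\eta$ and contain no reversal larger than $\eta$.

Raising $\eta$ repeatedly *decimates* the slope of least height, merging it with its two neighbors, until two slopes remain. A *cluster* $K$ is an ascent which is decimated at some stage, or the last ascent. Each $\eta$-ascent $I$ grows into exactly one cluster by absorbing decimated descents, and we then write $I\to K$.

Within an ascent, consider each excursion of $B$ below its running maximum. The part from the bottom of the excursion to its end is again an ascent, called a *child*. Let $Z_k$ be the sum of $({\rm height})^\phi$ over the descendants of generation $k$. Let $I_H$ be the part of $I$ before it first gains height $H$, and let $x_I$ be the left end of $I$. Define

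$$
\mu(I)=\lim_{H\uparrow{\rm height}(I)}\ \lim_{k\to\infty}Z_k(I_H),\qquad
\mu_K=\lim_{\eta\to0}\sum_{I\to K}\mu(I)\,\delta_{x_I}. \tag{2}
$$

**Theorem.** *The limits in Eq. (2) exist, and $S^*=\sum_K\mu(K)^2$ is almost surely finite and positive. There is a constant $c\in(0,\infty)$, depending on the distributions of $J$ and $h$, with the following property. For real continuous $f$ on the circle, put*

$$
A_L=c\,(DL)^{\phi/2},\qquad \Phi_L(f)=A_L^{-1}\sum_i f(i/L)\,\sigma_i^z .
$$

*Then, for every $n$,*

$$
\langle\Phi_L(f)^n\rangle\longrightarrow E_s\Big(\sum_K s_K\,\mu_K(f)\Big)^n \tag{3}
$$

*in probability and in all disorder moments. Here $E_s$ averages over independent symmetric signs $s_K$. On the same space, in probability,*

$$
\langle e^{i\Phi_L(f)}\rangle\to\prod_K\cos\mu_K(f),\qquad
\frac{-\ln\Delta E}{\sqrt{DL}}\to\max_{0\le t-t'\le1}[B(t)-B(t')]. \tag{4}
$$

*The ratio $S(0)/S_{\rm av}(0)$ converges, with all its moments, to $S^*/ES^*$. This variable has a universal law and is not constant.*

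## III. MAPPING TO A RANDOM WALK

Ground-state correlations of $\sigma^z$ are limits of those of planar classical ferromagnets, by the Trotter formula. We may therefore use the following standard facts [13].

- Correlations increase with $J$ and with longitudinal fields, and decrease with $h$. Also $\langle\sigma_A\sigma_{A'}\rangle\ge\langle\sigma_A\rangle\langle\sigma_{A'}\rangle$ (Griffiths).
- The magnetization is concave along rays of nonnegative longitudinal fields (GHS).
- In zero longitudinal field, an $n$-point function is at most the sum over pairings of products of two-point functions (Newman).
- The random-cluster representation holds, with the FKG inequality, monotonicity in the boundary conditions, and planar duality.

Let $m_i(l,r)$ be the magnetization at site $i$ when the spins at $l$ and $r$ are frozen to $+1$. Define

$$
M(l,r)=\sum_{l<i\le r}m_i(l,r).
$$

This depends only on the steps of the walk between $l$ and $r$. Shrinking the interval increases $m_i$, so $M$ is subadditive. For sites $i_k$ in arcs $I_k$ with disjoint interiors, freezing the ends of the arcs gives

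$$
\langle\sigma^z_{i_1}\cdots\sigma^z_{i_n}\rangle\le\prod_k m_{i_k}(I_k). \tag{5}
$$

**Lemma 1.** *For $l<i<r$,*

$$
m_i(l,r)\le\sum_{k=i}^{r-1}e^{V_k-V_l}+\sum_{k=l+1}^{i}\frac{h_r}{h_k}e^{V_r-V_k}. \tag{6}
$$

*Proof.* The frozen spins act as fields $J_l$ and $J_{r-1}$ on the free chain $l+1,\dots,r-1$. Call its Hamiltonian ${\cal H}_0$. By concavity, $m_i$ is at most the sum of the linear responses to these two fields.

We compute the first response with the edge-mode operator [14]. Put

$$
\alpha_k=\Big(\prod_{l<j<k}\sigma^x_j\Big)\sigma_k^z,\qquad \beta_k=\sigma^x_k\alpha_k .
$$

Then $[{\cal H}_0,\beta_k]=-2h_k\alpha_k+2J_k\alpha_{k+1}$, with the last term absent for $k=r-1$. Hence $\Psi=\sum_ke^{V_k-V_l}\beta_k$ satisfies $[{\cal H}_0,\Psi]=-2J_l\sigma^z_{l+1}$, and the response is

$$
2J_l\langle\sigma_i^z({\cal H}_0-E_0)^{-1}\sigma^z_{l+1}\rangle=-\langle\sigma_i^z\Psi\rangle .
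$$

For $k<i$ the matrix $\sigma_i^z\beta_k$ is real and antisymmetric, so its expectation in the real ground state is zero. The other $\sigma_i^z\beta_k$ have norm one. This gives the first sum in Eq. (6), and reflection gives the second. ∎

**Lemma 2.** *In the free chain $l,\dots,r$, for $l\le i<j\le r$,*

$$
C_{ij}\ge\Big(1-\sum_{k=i}^{j-1}\delta_k\Big)m_i(l,r)\,m_j(l,r),\qquad
\delta_k=\sum_{t=k}^{r-1}\frac{h_l}{J_t}e^{V_l-V_t}+\sum_{t=l}^{k}e^{V_t-V_r}. \tag{7}
$$

*Proof.* Use the random-cluster model in a finite Trotter rectangle with free boundary conditions. Reveal the dual cluster of the outer face.

Suppose this cluster contains none of the faces between $i$ and $j$ in the row at time zero. These faces then lie in one component of its complement. That component is bounded by an open circuit, and the conditional measure inside it is wired. By monotonicity and FKG, the conditional probability that both $i$ and $j$ are joined to the circuit is at least the product of their magnetizations in the wired rectangle.

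The probability that the face at $k+\frac12$ belongs to the revealed cluster is a dual magnetization. In the Trotter limit it is the magnetization of the dual chain, which has bonds $h$, fields $J$, and frozen spins at $l-\frac12$ and $r+\frac12$. Lemma 1 bounds it by $\delta_k$. A union bound completes the proof. ∎

Suppose now that all couplings appearing in Eqs. (6) and (7) have logarithms of modulus at most $\lambda$. For a margin $\zeta$, put $\varepsilon=2(r-l)^2e^{2\lambda-\zeta}$. The lemmas give four rules.

**(a)** If $\max_{[i,r]}V\le V_l-\zeta$ and $\min_{[l,i]}V\ge V_r+\zeta$, then $m_i(l,r)\le\varepsilon$.

**(b)** If $\min_{[i,r]}V\ge V_l+\zeta$, then $m_i(l',r)\ge(1-\varepsilon)m_i(l,r)$ for every $l'\le l$.

**(c)** If $\max_{[l,i]}V\le V_r-\zeta$, then $m_i(l,r')\ge(1-\varepsilon)m_i(l,r)$ for every $r'\ge r$.

**(d)** If $i<j$ both satisfy the conditions of (b) and (c), then $C_{ij}\ge(1-\varepsilon)m_i(l,r)m_j(l,r)$ in any system containing $[l,r]$.

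To obtain (b), take $j=r$ and $h_r\to0$ in Eq. (7). The second sum in $\delta_k$ disappears, and $C_{ir}$ becomes the magnetization with a free left end, which is at most $m_i(l',r)$ for $l'<l$. Rule (c) is the mirror image.

The *core* of a descent is the set of its sites satisfying the conditions of (a). The core of an ascent is the set satisfying those of (b) and (c).

## IV. RESULTS FOR THE ENERGY GAP

We first prove the second limit in Eq. (4). As in the work of Alcaraz, Hoyos and Pimenta on open chains [9], we use the lowest coefficients of a characteristic polynomial.

For each of the $L^2$ arcs of consecutive sites, divide the product of its internal bonds by the product of its fields. Let $\Theta$ be the sum of the squares of these ratios. We claim that, for arbitrary positive couplings,

$$
\pi^{-1/2}\le\Delta E\,\sqrt\Theta\le2\sqrt L . \tag{8}
$$

Put $P=\prod h_i$ and $b=\prod J_i/P$. In the free-fermion representation [1,15], the even and odd sectors have excitation energies $2e^\pm_\nu$. Here $e^\pm_\nu$ are the singular values of the two cyclic bidiagonal matrices with entries $h_i,J_i$ and determinants $P(1\pm b)$. The parity of each fermion vacuum is the sign of the determinant. The lowest odd state therefore lies above the ground state by

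$$
\Delta_{\rm odd}=Y+2e_1^-\,{\bf 1}_{b<1},\qquad
Y=\sum_\nu(e^+_\nu-e^-_\nu)=\frac1\pi\int_0^\infty\ln\frac{F_+}{F_-}\,d\omega ,
$$

where $e_1^\pm$ are the smallest singular values and $F_\pm=P^{-2}\prod_\nu[\omega^2+(e_\nu^\pm)^2]$.

Expanding the determinants over matchings of a cycle of length $2L$ gives

$$
F_+-F_-=4b,\qquad F_\pm=(1\pm b)^2+\Theta\omega^2+\cdots ,
$$

with nonnegative remaining terms. Thus $F_-\ge(1-b)^2+\Theta\omega^2$, while the product form gives $F_+\le(1+b)^2e^{\Theta\omega^2/(1+b)^2}$. Using also $\ln(F_+/F_-)\ge4b/F_+$, we find

$$
\frac{2b}{\sqrt\pi(1+b)}\le Y\sqrt\Theta\le2\min(1,b).
$$

Next, $\sum_\nu(e^\pm_\nu)^{-2}=\Theta/(1\pm b)^2$. Hence $|1-b|\le e_1^-\sqrt\Theta\le\sqrt L\,|1-b|$, and $\Delta_{\rm odd}$ obeys Eq. (8). An even excitation costs at least $4e_1^+\ge4/\sqrt\Theta$, so $\Delta E$ obeys it too.

With probability tending to one, $\frac12\ln\Theta$ is within $O(\ln L)$ of the largest increment of $V$ along an arc. The limit in Eq. (4) follows.

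## V. RESULTS FOR THE CLUSTER MOMENT

### A. Ascents and their children

Let $\tau$ be the first time the walk exceeds $\Gamma$. Let $P_\Gamma$ be its law conditioned on not going below $0$ before $\tau$, with expectation $E_\Gamma$. In this section $M=M(0,\tau)$.

Strict record times cut the walk into excursions. An excursion starts at a time $p$ and level $y=V_p$. It first attains its minimum at a time $a$, and ends with the next record at a time $q$. Its depth is $d=y-V_a$ and its gain is $\ell=V_q-y$. We call $[p,a]$ its descent and $[a,q]$ its child. For the unconditioned walk the excursions are independent and, given the descent, the child has law $P_d$.

Put $\lambda=\ln^2\Gamma$ and $\zeta=\ln^4\Gamma$. Write $f\preceq g$ for $f\le C(\ln\Gamma)^Cg$, and call a quantity *negligible* if it is smaller than every power of $1/\Gamma$.

We use standard consequences of the exponential moment, optional stopping and Wald's identities [16].

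- Gains and first-passage overshoots have uniformly exponential tails. The exit time from a strip of width $w$ has an exponential tail on the scale $w^2$. Couplings with $|\ln J|$ or $|\ln h|$ above $\lambda$ during $\Gamma^3$ steps have negligible probability.
- From $x\in[0,w]$, with $\zeta\le w\le3\Gamma$, the walk leaves $[0,w]$ at the top with probability $(x+O(\lambda))/w$. Its mean exit time is $O(w[\lambda+\min(x,w-x)])$.
- Let $\pi(x)$ be this probability for $w=\Gamma$, with $\pi(x)=1$ for $x>\Gamma$. Then $\pi(0)$ lies between two positive multiples of $1/\Gamma$. Negligible events therefore remain negligible under $P_\Gamma$.

Let $\bar\ell=E\ell$, and let $\nu$ be the law of $d$ divided by $\bar\ell$. Stopping at the exit from $[-x,0]$ gives

$$
\nu(d>x)=x^{-1}+O(x^{-2}\ln^2x). \tag{9}
$$

Let $f$ be a function of a child and its depth, bounded by a polynomial in the depth and the duration. Let $Tf$ be its sum over the excursions that start at levels $y\ge\sqrt\Gamma$, and put

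$$
g_f(y)=\int_{[0,y]}E_df\;\nu({\rm d}d).
$$

**Lemma 3.** *Up to negligible terms,*

$$
E_\Gamma Tf=\int_0^\Gamma g_f(y)\,dy+O\big(\lambda\sqrt\Gamma\,g_{|f|}(\Gamma)\big), \tag{10}
$$

$$
\|Tf\|_2\le\big(E_\Gamma T(f^2)\big)^{1/2}+C\Gamma\sup_{y\le\Gamma}|g_f(y)|+C\lambda\sqrt\Gamma\,g_{|f|}(\Gamma). \tag{11}
$$

*Also, for bounded Riemann-integrable $\psi(y,x)$ vanishing for small $x$,*

$$
E_\Gamma\sum_{\rm excursions}\psi(y/\Gamma,d/\Gamma)\to\iint_{0<x<y<1}\psi(y,x)\,x^{-2}\,dx\,dy . \tag{12}
$$

*Proof.* Under $P_\Gamma$, the excursion from level $y$ has density ${\bf 1}_{d\le y}\,\pi(y+\ell)/\pi(y)$ relative to an unconditioned one. For $y\ge\sqrt\Gamma$ and $\ell\le\lambda$, the ratio is $1+O(\lambda/\sqrt\Gamma)$.

For $f\ge0$, the conditional means of $f$ and $\ell$ are therefore $\bar\ell g_f(y)$ and $\bar\ell$, with this relative error. So $E_\Gamma Tf$ equals $E_\Gamma\sum g_f(y)\ell$ with the same relative error. The latter is a Riemann sum of a monotone function, of mesh at most $\lambda$. This proves Eq. (10), after splitting a general $f$ into positive and negative parts. The same Riemann sum, with Eq. (9), proves Eq. (12).

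For Eq. (11), subtract the conditional mean from each term. The differences form a martingale whose second moment is at most $E_\Gamma T(f^2)$. The number of terms has $L^2$ norm $O(\Gamma)$, since each gain exceeds a fixed constant with conditional probability bounded below. This bounds the sum of the conditional means. ∎

### B. The moment is almost additive

**Lemma 4.** *$M=TM+\Delta$, where $E_\Gamma|\Delta|\preceq\Gamma$ and $E_\Gamma\Delta^2\preceq\Gamma^3$.*

*Proof.* For an excursion from level $y$, let $q'$ be the first time the walk exceeds $y+\zeta$. Call a site of its descent *good* if it is in the core of that descent. Call a site $i$ of its child good if

$$
\max_{[a,i]}V\le y-\zeta,\qquad \min_{[i,q']}V\ge V_a+\zeta .
$$

By rule (a), a good descent site has negligible $m_i(0,\tau)$.

For a good child site, put $q''=\min(q',\tau)$. Move the right end from $q$ to $q''$ by rule (c), the left end from $a$ to $0$ by rule (b), and the right end from $q''$ to $\tau$ by rule (c). Outside a negligible event this gives

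$$
(1-3\varepsilon)\,m_i(a,q)\le m_i(0,\tau)\le m_i(a,q), \tag{13}
$$

with $\varepsilon$ negligible. It remains to count the bad sites.

Consider an unconditioned excursion from level $0$. Cut it off if it falls below $-\Gamma$, in which case it consists of a descent only. We claim that its mean number of bad sites is $\preceq1$.

Condition on the walk up to a time $i$ before the end, with $V_i=-x$ and minimum so far $-u\le-x$. Except in two cases treated below, site $i$ can be bad only if the future walk does one of the following:

1. It is at some time above $-\zeta$, and then falls to $-x$ or below before exceeding $0$.
2. It is at some time below $-u+\zeta$, and then exceeds $0$ without falling below $-u-\zeta$.
3. It exceeds $0$, and then falls below $-x+\zeta$ before exceeding $\zeta$.

Each has probability $O(\zeta/(x+\zeta))$. Reversing the first $i$ steps turns $i$ into a weak record time at height $x$. The mean number of sites with $x$ in a given unit interval is therefore bounded, and summing over $x\le\Gamma$ gives $O(\zeta\ln\Gamma)$.

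The first exception is a site in a child that has already exceeded $-\zeta$. Given $d$, the mean number of these is $\preceq1+d$, by the exit-time estimate. By Eq. (9), the integral over $d\le\Gamma$ is $\preceq1$.

The second exception is a site in a cut-off descent that has already fallen below $-\Gamma+\zeta$. That level is reached with probability $O(1/\Gamma)$, and the mean remaining time is $O(\zeta\Gamma)$. This proves the claim.

Under $P_\Gamma$, for $y\ge\sqrt\Gamma$, the law of the walk from $p$ to $q'$ has density at most $2$ relative to the unconditioned law, outside a negligible event. There are $O(\Gamma)$ such excursions on average. The earlier excursions occupy $\preceq\Gamma$ sites, again outside a negligible event. Hence $E_\Gamma|\Delta|\preceq\Gamma$.

Finally, $|\Delta|\le\tau\preceq\Gamma^2$ outside a negligible event, which gives the second bound. ∎

These errors are smaller than the main terms because $\phi>3/2$.

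### C. The mean moment

**Lemma 5.** *$E_\Gamma M=(c+o(1))\Gamma^\phi$ with $0<c<\infty$, and $g_M(y)=O(y^{\phi-1})$.*

This defines the constant $c$ of the Theorem.

*Proof.* We first show that $u(\Gamma)=E_\Gamma M$ grows at least as $\Gamma^{3/2}$.

Call a path *regular* if $\tau\le\Gamma^3$ and all its couplings have logarithms of modulus at most $\ln^2\Gamma$. Call a site *central* if $\max_{[0,i]}V\le\Gamma-\sqrt\Gamma$ and $\min_{[i,\tau]}V\ge\sqrt\Gamma$. Let $r(\Gamma)\le u(\Gamma)$ be the mean of $\sum_{\rm central}m_i(0,\tau)$, counted only on regular paths.

Fix a small $\delta$ and consider excursions with

$$
d\ge\delta\Gamma,\qquad y-d\ge\delta\Gamma,\qquad y\le(1-\delta)\Gamma .
$$

Take a site which is central in a regular child of such an excursion, both notions referring to the child's own height $d$. The site is good, and is central in the parent, provided the walk stays above $V_a+\zeta$ on $[q,q']$ and above $\sqrt\Gamma$ on $[q,\tau]$. The parent is regular provided the rest of the path has suitably bounded couplings and duration at most $\delta\Gamma^3$.

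The conditions on the future have conditional probability $1-o(1)$. Those on the path before $a$ fail with negligible probability. Given that path, a regular child has density $1+o(1)$ relative to $P_d$.

Suppose that $r(d)\ge c_0d^{3/2}$ for $\delta\Gamma\le d\le(1-\delta)\Gamma$. Equations (12) and (13) then give

$$
r(\Gamma)\ge(1-o(1))\,c_0\Gamma^{3/2}\int_{2\delta}^{1-\delta}dy\int_\delta^{y-\delta}x^{-1/2}dx ,
$$

where $o(1)$ is independent of $c_0$. The double integral tends to $4/3$ as $\delta\to0$. For small $\delta$ and all $\Gamma$ above some $\Gamma_0$, the bound therefore propagates.

It holds initially on $[\delta\Gamma_0,\Gamma_0]$ for some $c_0>0$. Indeed, with probability at least $1/2$ the path is regular and has a central site, and on such paths $m_i$ is bounded below by compactness.

Now put $G=g_M$ and $v(\Gamma)=\int_0^\Gamma G$. The lower bound and Eq. (9) give $G(y)\ge c_1\sqrt y$. Lemmas 3 and 4 then yield

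$$
u(y)=v(y)+O\big(y^{2/3}G(y)\big).
$$

By Eq. (9),

$$
G(y)-G(y/2)\le Cy^{-1}[v(y)+y^{2/3}G(y)] ,
$$

while $G(y/2)\le2v(y)/y$ by monotonicity. Thus $G(y)\le Cv(y)/y$. It follows that $v(2y)\le Cv(y)$ and $u=v\,(1+O(y^{-1/3}))$.

Consider

$$
W(y)=y^{1-\phi}G(y)+(\phi-1)y^{-\phi}v(y),
$$

which is positive and comparable to $y^{-\phi}v$. Since $\phi(\phi-1)=1$,

$$
dW=y^{1-\phi}\big[u(y)\,\nu(dy)-v(y)\,y^{-2}dy\big].
$$

Replace $u$ by $v$ and integrate by parts using Eq. (9). This gives $W(y')=W(y)(1+O(y^{-1/3}))$ for $y\le y'\le2y$. The errors are summable over dyadic scales, so $W$ has a finite positive limit. The lemma follows from $(y^{\phi-1}v)'=y^{2\phi-2}W$. ∎

### D. The moment of a given ascent

For the walk, put $Z_0=\Gamma^\phi$ and $Z_k=TZ_{k-1}$. Define $Z^\delta_k$ in the same way, but keep only children whose depth is at least $\delta$ times the height of their parent.

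**Lemma 6.**

$$
\lim_{k\to\infty}\ \limsup_{\delta\to0}\ \limsup_{\Gamma\to\infty}\ \Gamma^{-\phi}E_\Gamma|M-cZ_k^\delta|=0 . \tag{14}
$$

*Proof.* By Eqs. (9) and (10), the operator $T$ asymptotically multiplies a mean proportional to $d^\phi$ by $1$. It multiplies a mean proportional to $d^{2\phi}$ by

$$
\rho=\frac1{2\phi(2\phi-1)}=\frac1{5+\sqrt5}<1 .
$$

Let $\kappa(\Gamma)=\sup_{d\le\Gamma}E_dM^2/(1+d)^{2\phi}$, which is finite because $M\le\tau$. Equation (11) and Lemmas 4 and 5 give

$$
\Gamma^{-\phi}\|M\|_2\le\sqrt{(\rho+o(1))\kappa(\Gamma)}+C .
$$

Hence $\kappa$ is bounded.

The differences $f_k=M-cZ_k$ satisfy $f_k=Tf_{k-1}+\Delta$. By induction their means are $o(\Gamma^\phi)$. Equation (11) then gives, again by induction,

$$
\limsup_{\Gamma\to\infty}\Gamma^{-2\phi}E_\Gamma f_k^2\le C\rho^k .
$$

Finally, $0\le Z_k^\delta\le Z_k$. Their means are asymptotic to $\theta_\delta^k\Gamma^\phi$ and $\Gamma^\phi$ respectively, where

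$$
\theta_\delta=\int_\delta^1(1-x)x^{\phi-2}dx\to1 .
$$

This proves Eq. (14). ∎

We also need the Brownian counterpart. Each $I_H$ is the first rise of height $H$ above the running minimum, seen from some rational starting time. By the decompositions of Itô and Williams [16], such a rise is a three-dimensional Bessel process stopped at $H$. Its excursions below the maximum are Poisson, with intensity $x^{-2}dx\,dy$ for depth $x$ and level $y$ in $0<x<y<H$. Given their depths, the children are independent rises of the same kind.

So $Z_k(I_H)$ is an additive branching martingale [17], bounded in $L^2$ because $\rho<1$. Call its limit $\mu(I_H)$. This increases with $H$, and $Z_k^\delta\uparrow Z_k$ as $\delta\downarrow0$. For $H=1$,

$$
\mu\overset{d}{=}\sum_jx_j^\phi\mu_j,\qquad E\mu=1,\qquad{\rm var}\,\mu=\frac1{4+\sqrt5}. \tag{15}
$$

Here the $x_j$ are Poisson on $(0,1)$ with intensity $(1-x)x^{-2}$, and the $\mu_j$ are independent copies of $\mu$. Since there are infinitely many $x_j$, the probability that $\mu=0$ is either $0$ or $1$. Hence $\mu>0$ almost surely.

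## VI. RESULTS FOR CORRELATION FUNCTIONS

### A. Uniform bounds

Put $\bar m(r)=E\,m_0(-r,r)$. Cut the unconditioned walk into independent pieces, each an excursion cut off at depth $\Gamma$.

By Wald's identity and Eq. (9), the mean duration of a piece is at least a constant times $\Gamma$. By the count of bad sites in Lemma 4, and by Lemma 5, its mean value of $M$ is $O(\Gamma^{\phi-1})$. The renewal-reward theorem therefore bounds the spatial average of $m_i(\text{piece containing }i)$ by $C\Gamma^{\phi-2}$.

If this piece lies within distance $r$ of $i$, that quantity bounds $m_i(i-r,i+r)$. Otherwise the walk stays in a strip of width $\Gamma$ throughout an outer quarter of $[i-r,i+r]$. This event has probability at most $Ce^{-c_2r/\Gamma^2}$, and it is independent of the couplings in the middle half.

Taking $\Gamma$ to be a small multiple of $\sqrt r$ gives

$$
\bar m(r)\le Cr^{\phi/2-1}+\tfrac14\bar m(\lfloor r/2\rfloor).
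$$

Therefore $\bar m(r)\le C(1+r)^{-x}$, where $x=1-\phi/2$.

Now expand $M(0,n)^p$. Surround each of the $p$ sites by a window reaching halfway to the nearest other site or endpoint. The windows are independent. Each spacing between sites enters the resulting bound with an exponent at most $2x<1$, and the exponents add up to $px$. Summing over positions gives

$$
\|M(0,n)\|_p\le C_p\,n^{\phi/2}. \tag{16}
$$

On the ring, let $M^*(n)$ be the largest $M$ among arcs of length at most $n$. Let $N(n)$ be the sum of $C_{ij}$ over pairs at distance at most $n$, and let $Q=LS(0)$ be the full sum. Then, for $\delta L\ge1$,

$$
\|M^*(\delta L)\|_2\le C\delta^{(\phi-1)/2}L^{\phi/2},\qquad
EN(\delta L)\le C\delta^{\phi-1}L^\phi,\qquad
\|Q\|_p\le C_pL^\phi . \tag{17}
$$

For the first bound, write an arc as a union of dyadic intervals, at most two of each length. By Eq. (16), the largest $M$ among those of length $2^k$ has $L^2$ norm at most $C(L/2^k)^{1/2}2^{k\phi/2}$. Sum this over $k$.

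For the other two, bisect an arc repeatedly. By Eq. (5), the correlations between two halves sum to at most twice the product of their values of $M$. Since $2^\phi>2$, the sum of $C_{ij}$ within an arc of length $n$ has $L^p$ norm $O(n^\phi)$. The pairs counted in $N(\delta L)$ are covered by $O(1/\delta)$ arcs of length $O(\delta L)$.

For an arc $A$, Eq. (5) also gives

$$
R(A):=\sum_{i\in A}\sum_jC_{ij}\le N(|A|)+M^*(|A|)\,M^*(L). \tag{18}
$$

Thus short arcs carry little weight, wherever they lie.

### B. Moments of the slopes

Fix $\eta$. For large $L$, each $\eta$-extremum of $B$ has a corresponding extremum of $V$, which converges to it in rescaled position and value. We use the same symbols for corresponding slopes. We claim that, for each $\eta$-ascent,

$$
M(I)/A_L\to\mu(I)\quad\text{in probability}. \tag{19}
$$

Fix a rational $H$ and put $\Gamma=H\sqrt{DL}$. Suppose an $\eta$-ascent higher than $H$ starts at site $a$. Going backwards from $a$, the walk rises by $\eta\sqrt{DL}/2$ before falling below $V_a$. Going forwards, it rises by $\Gamma$ before doing so.

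These two conditions use disjoint steps, and each has probability $O(L^{-1/2})$. Summing over the $L$ choices of $a$ gives

$$
E\sum_{I}|M-cZ_k^\delta|(I_H)\le C_{\eta,H}\,E_\Gamma|M-cZ_k^\delta| ,
$$

where the sum is over ascents satisfying the two conditions.

The quantity $Z_k^\delta$ involves finitely many excursion depths, and it is almost surely continuous at the Brownian path. Lemma 6 therefore gives $M(I_H)/A_L\to\mu(I_H)$.

Let $H'<H$. Subadditivity and rule (c) give

$$
(1-o(1))\,[M(I_H)-M(I_H\setminus I_{H'})]\le M(I)\le M(I_H)+M(I\setminus I_H).
$$

As $H'$ approaches the height of $I$, the two omitted arcs shrink to a point on the scale $L$. Equation (17) now proves both Eq. (19) and the finiteness of $\mu(I)$.

### C. Decimation

From now on take $\lambda=\ln^2L$ and $\zeta=\gamma\sqrt L$. The error $\varepsilon$ in rules (a)–(d) is then smaller than every power of $1/L$.

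Only finitely many slopes occur when the $\eta$-slopes are decimated, and neighboring slopes almost surely have different heights. Take $\gamma$ so small that all these differences exceed $\zeta$ for large $L$.

Sites outside the cores of the $\eta$-slopes lie in finitely many arcs around the extrema. The rescaled lengths of these arcs vanish as $L\to\infty$ and then $\gamma\to0$, because each slope has a unique maximum and minimum.

*When a descent is decimated,* the two adjacent ascents merge. By rules (b) and (c), a core site of either keeps its magnetization up to a factor $1-\varepsilon$. It is also a core site of the merged ascent.

*When an ascent is decimated,* let $[l,r]$ be its union with the two adjacent descents. Rule (a) gives $m_i(l,r)\le\varepsilon$ for every site $i$ of the ascent. All surviving ascents lie outside $(l,r)$.

Let $i$ and $j$ be core sites of distinct $\eta$-ascents $I$ and $I'$. These two observations, with Eq. (5) and rule (d), give

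$$
\begin{aligned}
C_{ij}&=(1-o(1))\,m_i(I)\,m_j(I')&&\text{if $I,I'$ grow into the same cluster,}\\
C_{ij}&\le\varepsilon&&\text{otherwise.}
\end{aligned} \tag{20}
$$

The same observations show that the moments are additive. Let $\tilde I$ be an ascent at a larger scale. Core sites of the $\eta$-ascents that grow into $\tilde I$ keep their magnetizations. Sites in decimated ascents, and in cores of $\eta$-descents, contribute negligibly to $M(\tilde I)$. The remaining short arcs are controlled by Eq. (17). Passing to the limit with Eq. (19) gives

$$
\mu(\tilde I)=\sum_{I\text{ growing into }\tilde I}\mu(I). \tag{21}
$$

As $\eta\to0$, the longest $\eta$-slope shrinks to a point, since $B$ is monotone on no interval. Equation (21) therefore shows that $\mu_K$ exists and has total mass $\mu(K)$. Equations (17) and (19) also give $\max_I\mu(I)\to0$.

### D. All correlation functions

Odd correlations vanish by symmetry, so let $n$ be even. First take $n$ core sites in distinct $\eta$-slopes. There are three cases.

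1. One site lies in a descent. Then the correlation is at most $\varepsilon$, by Eq. (5) and rule (a).
2. All sites lie in ascents, and each cluster receives an even number of them. Then the correlation is $(1-o(1))\prod_km_{i_k}(I_k)$. The upper bound is Eq. (5). For the lower bound, pair the sites within clusters and use the Griffiths inequality and Eq. (20).
3. All sites lie in ascents, and some cluster receives an odd number. In the random-cluster representation, a configuration can then contribute only if two sites assigned to different clusters are connected. By Eq. (20), the correlation is at most $n^2\varepsilon$.

In every other $n$-tuple, either two sites share a slope or one site lies outside the cores. Suppose all slopes are shorter than $\delta L$. Newman's inequality bounds the total contribution of these tuples by

$$
C_nQ^{n/2-1}\Big[N(\delta L)+\max_{|A|\le\delta L}R(A)+\sum_{A\ \text{non-core arc}}R(A)\Big].
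$$

By Eqs. (17) and (18), this is $o(A_L^n)$ in probability as $L\to\infty$, then $\gamma\to0$, then $\eta\to0$ and $\delta\to0$.

In the same limit, by Eq. (19) and uniform continuity of $f$, the difference between $\langle\Phi_L(f)^n\rangle$ and

$$
{\sum}'\ \prod_{k=1}^n f(x_{I_k})\,\mu(I_k) \tag{22}
$$

tends to zero. The prime restricts the sum to distinct $\eta$-ascents, an even number growing into each cluster.

Take first $n=2$ and $f=1$. By Eq. (21) and $\max_I\mu(I)\to0$, the sum (22) increases to $\sum_K\mu(K)^2$ as $\eta\downarrow0$. Since $Q/A_L^2$ is bounded in probability, $S^*$ is finite. Dominated convergence then gives $\sum_I\mu(I)^2\to0$.

For general $n$, allow repeated ascents in Eq. (22). By Khintchine's inequality, this changes the sum by at most

$$
C_{n,f}\,(S^*)^{n/2-1}\sum_I\mu(I)^2 .
$$

The unrestricted sum is

$$
E_s\Big(\sum_Ks_K\sum_{I\to K}f(x_I)\mu(I)\Big)^n ,
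$$

which converges to the right side of Eq. (3). This proves convergence in probability.

Newman's inequality also gives

$$
\langle\Phi_L(f)^{2k}\rangle\le(2k-1)!!\,\big(\|f\|_\infty^2Q/A_L^2\big)^k .
$$

With Eq. (17), this yields convergence of all disorder moments. It also allows the exponential series to be summed, which proves the first limit in Eq. (4).

## VII. THE STRUCTURE FACTOR

Take $n=2$ in Eq. (3). By polarization and uniform approximation, for every continuous $F$ on the torus,

$$
A_L^{-2}\sum_{i,j}F(i/L,j/L)\,C_{ij}\to\sum_K\iint F\,d\mu_K\,d\mu_K , \tag{23}
$$

with all moments. In particular, jointly for any fixed integers $k$,

$$
\frac{S(2\pi k/L)}{c^2D^\phi L^{\phi-1}}\to\sum_K\Big|\int e^{2\pi ikx}\mu_K(dx)\Big|^2 . \tag{24}
$$

The right side depends only on $B$, so its law is universal. For $k=0$ it is $S^*$, which is positive by the remark after Eq. (15). Therefore $S(0)/S_{\rm av}(0)\to S^*/ES^*$.

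It remains to show that $S^*$ is not constant. For small $\delta$, define

$$
\chi(B)=\min\Big\{1,\ \Big(-\max_{\delta\le t-t'\le1}[B(t)-B(t')]\Big)^+\Big\}.
$$

This function is bounded and continuous, and it decreases when the increments of the path increase. Its mean is positive, because Brownian motion stays close to a decreasing straight line with positive probability.

Evaluated on the rescaled walk, $\chi$ decreases with each $J_i$ and increases with each $h_i$. The sum $N(2\delta L)$ has the opposite monotonicity. Harris's inequality for independent variables [13] and Eq. (17) give

$$
E[\chi\,N(2\delta L)]\le C\delta^{\phi-1}L^\phi\,E\chi .
$$

When $\chi(B)>0$, every ascent, and hence every cluster, is shorter than $\delta$. In Eq. (23) choose $0\le F\le1$, equal to $1$ at distances up to $\delta$ and to $0$ beyond $2\delta$. Letting $L\to\infty$ gives

$$
E[\chi S^*]\le C\delta^{\phi-1}E\chi .
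$$

Since $\delta$ is arbitrary, $S^*$ takes arbitrarily small values with positive probability. As $ES^*>0$, it is not constant. This completes the proof of the Theorem. ∎

In particular, the standard deviation of $S(0)$ divided by its mean tends to a universal number that is finite and strictly positive.

## VIII. CONCLUSIONS

On large scales, the $\sigma^z$ statistics of the critical ground state are those of independent clusters, each pointing up or down as a whole. Their shapes, their magnetic moments and the logarithm of the gap are all functions of one Brownian path. Microscopic quantum fluctuations survive only in the amplitude $c$.

This determines the limiting distribution of the structure factor, for which Ref. [1] gave numerical evidence of a finite relative width. It also determines the limiting quantum distribution of the total magnetization in each sample.

Three limitations should be noted. The law of $S^*$ is specified by Eqs. (2) and (24), but we have no closed form for its density, and no rate of convergence. The theorem concerns spatially summed correlations, so it does not describe the exponentially small correlation of a typical pair of spins. Finally, the argument uses the one-dimensional structure in Lemmas 1 and 2, and leaves open the questions about higher dimensions raised in Ref. [1].
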